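\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\size}{\mathsf{Size}}
\newcommand{\mass}{\mathsf{M}}
\newcommand{\RC}{\mathscr{R}}
\newcommand{\IC}{\mathbf{I}}
\newcommand{\cc}{\check{\mathscr{C}}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mr}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On the attainment of the infimum in the size minimizing Plateau problem}
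\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fang, Feuvrier and Liu proved that the size minimizing problem for integral currents and Plateau's problem with \v Cech homology have the same infimum when the boundary is a Lipschitz neighborhood retract of measure zero. We show that an integral current attains this infimum when the boundary is a closed $C^1$ curve, or a finite $C^1$ network, in any $\R^n$. No convexity is assumed. For $n\geq4$ we construct a bi-Lipschitz Jordan curve for which the infimum is not attained. We also remove the retract hypothesis from the equality of the two infima, in all dimensions.
\end{abstract}

\section{Introduction and notation}

Plateau's problem asks for a surface of least area with a prescribed boundary. In the theory of Federer and Fleming \cite{FF}, surfaces are integral currents. One may minimize their mass, which counts area with multiplicity, or their size, which does not. Size is the functional that allows the triple junctions of soap films. A bound on size gives no bound on mass, so the compactness theorem does not apply, and the existence of size minimizers has remained open. Morgan \cite{Morgan} proved existence in codimension one for a smooth boundary lying on the boundary of a convex body. De Pauw and Hardt \cite{DH} solved approximating problems.

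Reifenberg \cite{Reifenberg} minimized Hausdorff measure among compact sets that span the boundary in \v Cech homology. Here minimizers exist for every compact boundary and every coefficient group \cite{Fang}. De Pauw \cite{DePauw} compared the two problems in $\R^3$. Fang, Feuvrier and Liu \cite[Theorem 1.2 and Corollary 1.3]{FFL} proved that the infima for $d$-dimensional surfaces agree when the boundary lies in a compact Lipschitz neighborhood retract $B$ with $\HM^d(B)=0$.

A size minimizer therefore exists as soon as some \v Cech minimizer carries a current of finite mass with the right boundary. The usual way to produce one is to retract a neighborhood onto the minimizer, which requires its structure near the boundary. For curves, David \cite{D22} described this structure in many cases, but not where three sheets meet along the curve. David and Labourie \cite{DL} solved the related sliding problem for $C^{1,\alpha}$ curves under a convexity-type assumption that excludes this case. De Lellis and Glaudo \cite{DG} have classified the minimizing cones in $\R^3$ that contain a boundary line, and Tissot \cite{Tissot} has obtained least area sets from infinite coverings. To our knowledge, the existence of a size minimizing integral current was not known for a general smooth curve in $\R^3$.

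In this paper we prove existence for curves in every codimension, without constructing a retraction. We first fix notation. The measure $\HM^d$ is normalized to agree with Lebesgue measure on $\R^d$, and $\B(x,r)$ is a closed ball. We write $\RC_d(\R^n)$ and $\IC_d(\R^n)$ for the rectifiable and the integral currents with compact support \cite{Federer}. The mass of $S$ is $\mass(S)$, and $\size(S)$ is the $\HM^d$ measure of the set where its multiplicity is nonzero.

Let $T$ be the boundary of an element of $\RC_d(\R^n)$, and let $B\supseteq\spt T$ be compact. We denote by $\cc(B,T)$ the class of compact sets $E\supseteq B$ such that $T$ bounds a rectifiable current in every neighborhood of $E$. By the continuity of \v Cech homology, this says that the class of $T$ in $\check{\mathsf H}_{d-1}(B;\Z)$ vanishes in $E$.

A \emph{$C^1$ network} is a finite union of compact embedded $C^1$ arcs that meet only at endpoints, and that leave each common endpoint in pairwise distinct directions. Finite disjoint unions of $C^1$ Jordan curves and finite polygonal graphs are examples.

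\begin{theorem}\label{thm:exist}
Let $n\geq3$, let $\Gamma\subseteq\R^n$ be a $C^1$ network, and let $T\in\IC_1(\R^n)$ satisfy $\partial T=0$ and $\spt T\subseteq\Gamma$. Then
\[
\min\{\size(S):S\in\IC_2(\R^n),\ \partial S=T\}=\min\{\HM^2(E):E\in\cc(\Gamma,T)\},
\]
and both minima are attained. More precisely, every minimizer on the right contains the support of some $S\in\IC_2(\R^n)$ with $\partial S=T$, whose multiplicity at $x$ is at most $C(1+|\log\dist(x,Z)|)$ for some constant $C$ and some finite set $Z$.
\end{theorem}

One cannot replace $C^1$ by Lipschitz. In particular, size minimizers need not exist under the hypotheses of \cite{FFL}, since a bi-Lipschitz circle is a Lipschitz neighborhood retract.

\begin{theorem}\label{thm:counter}
For every $n\geq4$ there is an oriented curve $\Gamma\subseteq\R^n$, the image of a circle under a bi-Lipschitz map, such that $\inf\{\size(S):S\in\RC_2(\R^n),\ \partial S=[\Gamma]\}$ is not attained.
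\end{theorem}

The equality of the infima, on the other hand, needs no regularity.

\begin{theorem}\label{thm:equal}
Let $1\leq d\leq n$ and let $B\subseteq\R^n$ be any compact set with $\HM^d(B)=0$. If $T$ is the boundary of an element of $\RC_d(\R^n)$ and $\spt T\subseteq B$, then
\[
\inf\{\size(S):S\in\RC_d(\R^n),\ \partial S=T\}=\inf\{\HM^d(E):E\in\cc(B,T)\}.
\]
\end{theorem}

We do not settle existence for smooth boundaries when $d\geq3$, nor for Lipschitz curves in $\R^3$.

The plan is as follows. In Section 2 we give the faces of a \v Cech minimizer multiplicities in a large group. There may be infinitely many faces near $\Gamma$, and the task is to solve the linear relations between their multiplicities by integers of moderate growth. Section 3 studies blow-up limits. In Section 4 a Liouville theorem shows that new multiplicities cannot propagate in thin tubes along $\Gamma$. In Section 5 we deduce that the linear system has bounded complexity at each scale. Section 6 constructs the Lipschitz curve, and the three theorems are proved in Section 7. The use of density gaps and of induction on density follows a familiar pattern, see for instance \cite{Edelen}. Lemma \ref{le:algebra} adapts the proof that graphs of bounded tree-depth have bounded cores \cite{NO}.

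\section{\v Cech minimizers}

In Sections 2--5, $\Gamma$ and $T$ are as in Theorem \ref{thm:exist}. The multiplicity of $T$ is constant on each arc. Discarding some arcs, we assume $\Gamma=\spt T\neq\emptyset$. A minimizer $E_0$ of $\HM^2$ in $\cc(\Gamma,T)$ exists by \cite{Fang}.

\begin{lemma}
The set $E=\Gamma\cup\spt(\HM^2\mr E_0)$ belongs to $\cc(\Gamma,T)$.
\end{lemma}
\begin{proof}
Put $f=\dist(\cdot,E)$. Since $\HM^2(E_0\setminus E)=0$, the compact set $E_0\cap\{f=t\}$ is $\HM^1$-null for almost every $t>0$. It is then covered by a finite disjoint union $W$ of open balls contained in $\{f<2t\}$. Take $S$ with $\partial S=T$ supported in the neighborhood $W\cup\{f\neq t\}$ of $E_0$. For almost every $t'$ near $t$, the slice of $S$ by $\{f=t'\}$ is an integral cycle in $W$, so it bounds in $W$. Hence $T$ bounds in $\{f<2t\}$.
\end{proof}

We fix this set $E$. By a \emph{minimal set} in an open set $U$ we mean a two-dimensional Almgren minimal set that is the support of its area measure. Lipschitz deformations supported away from $\Gamma$ preserve $\cc(\Gamma,T)$, so $E\setminus\Gamma$ is minimal in $\R^n\setminus\Gamma$. A point of a minimal set is \emph{regular} if the set is a smooth surface near it. It is \emph{triple} if the set consists near it of three $C^1$ sheets meeting at $120^\circ$ along a $C^1$ arc. We use the following interior results.
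\begin{enumerate}
\item[(M1)] A minimal set $F$ is rectifiable and stationary, and $\pi r^2\leq\HM^2(F\cap\B(x,r))\leq C(n)r^2$ if $x\in F$ and $\B(x,2r)\subseteq U$ \cite{Almgren,DS}. The points that are neither regular nor triple have no accumulation point in $U$ \cite{Taylor,D09,D10}.
\item[(M2)] A sequence of minimal sets in open sets exhausting $U$ has a subsequence converging to a minimal set in $U$, both locally in Hausdorff distance and as measures \cite{D03,D09}.
\item[(M3)] Let $F_j\to F$ as in (M2), and let $j$ be large. Near a regular point of $F$, the set $F_j$ is a smooth graph over $F$, converging in $C^1$ \cite{A72}. Near a triple point of $F$, it consists of three sheets that meet along an arc of triple points and converge to the sheets of $F$ \cite{D09,D10,Simon}.
\end{enumerate}
Spheres meet minimal sets in $\HM^2$-null sets, because $\Delta|x-z|^2=4$ on the regular part.

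Let $E^\circ$ be the set of regular and triple points of $E\setminus\Gamma$. A \emph{face} is a component of the regular part. A \emph{weight} with values in an abelian group is a locally constant function of oriented regular points with two properties. It changes sign with the orientation. At each triple point, the values on the three sheets, oriented to induce the same orientation on their common arc, add up to zero.

Let $G$ be the group of integer sequences modulo those that are eventually zero. It is torsion free, and contains $\Z$ as the constants. Choose $S_\nu\in\IC_2(\R^n)$ with $\partial S_\nu=T$, supported within distance $1/\nu$ of $E$. Given an oriented regular point $x$, take a small transversal $(n-2)$-disk $D$ through $x$, oriented accordingly. The intersection number $S_\nu\cdot D$ is defined for large $\nu$. Let $\theta(x)\in G$ be the class of this sequence. By homotopy invariance, $\theta$ does not depend on $D$ and is locally constant.

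If a piecewise smooth $(n-2)$-cycle $\Sigma\subseteq\R^n\setminus\Gamma$ meets $E$ only at regular points, and transversally, then
\begin{equation}\label{eq:flux}
\sum_{x\in\Sigma\cap E}\theta(x)=\operatorname{link}(T,\Sigma),
\end{equation}
since both sides equal $S_\nu\cdot\Sigma$ for large $\nu$. Small spheres around triple arcs show that $\theta$ is a weight. The \emph{value} of a face means its value under $\theta$, unless another weight is named. All sets of values below are symmetric under $g\mapsto-g$.

\begin{lemma}\label{le:surgery}
Let $Q_1,\dots,Q_p$ be disjoint oriented closed Lipschitz disks in the regular part of $E$, with values $b_i=(b_i(\nu))_\nu$. Let $K$ be a compact set in which $\sum b_i(\nu)\partial Q_i$ bounds an integral current for all large $\nu$. Then $\HM^2(K)\geq\sum\HM^2(Q_i)$.
\end{lemma}
\begin{proof}
Let $\psi$ be a Lipschitz map that fixes $E$ and is the nearest point projection onto $E$ near $\bigcup Q_i$. By the constancy theorem, $\psi_\sharp S_\nu=b_i(\nu)[E]$ near $Q_i$ for large $\nu$. Subtract $\sum b_i(\nu)Q_i$ and add the filling in $K$. This shows that $K\cup(E\setminus\bigcup\operatorname{int}Q_i)\in\cc(\Gamma,T)$, and the minimality of $E$ gives the inequality.
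\end{proof}

\section{Blow-up limits}

Points of $E$ are of three kinds. Those of $E\setminus\Gamma$ are \emph{interior points}. Those near which $\Gamma$ is a $C^1$ curve through the point are \emph{edge points}. The finitely many others are \emph{vertices}. Let $\ell(z)$ be the minimum of $1$ and, respectively, the distance from $z$ to $\Gamma$, the distance from $z$ to the vertices, and $1$. Put
\[
E_{z,r}=(E-z)/r,\qquad \Gamma_{z,r}=(\Gamma-z)/r,\qquad \Theta(z,r)=\frac{\HM^2(E\cap\B(z,r))}{\pi r^2}.
\]
A \emph{blow-up sequence} is a sequence $(E_j,\Gamma_j)=(E_{z_j,r_j},\Gamma_{z_j,r_j})$, with all $z_j\in E$ of one kind and $r_j/\ell(z_j)\to0$, that converges locally in Hausdorff distance to a pair $(F,\Lambda)$. We call $F$ a \emph{limit} of that kind. For interior limits $\Lambda$ is empty. For edge limits it is a line $L$, and $\Gamma_j\to L$ locally in $C^1$. For vertex limits it is a finite union of rays.

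Summing (M1) over Whitney balls gives
\begin{equation}\label{eq:area}
\HM^2\big(E\cap\B(z,r)\cap\{\dist(\cdot,\Gamma)\leq\delta r\}\big)\leq C\delta r^2\qquad(0<\delta\leq1).
\end{equation}
So $F\setminus\Lambda$ is minimal, and $\HM^2\mr E_j\to\HM^2\mr F$ on all of $\R^n$. By diagonal arguments, the limits of each kind form a compact family, and tangent cones and blow-downs of limits are again limits. We use one such argument repeatedly: a statement that holds for each fixed scale $t$ and large $j$ also holds for scales $t_j$ tending to $0$ or $\infty$ \emph{slowly} enough.

Fix a metric for the convergence of pairs. We say that $(z,r)$ is \emph{$\eps$-close} to a limit $F$ if $z$ is of the same kind, $r\leq\eps\ell(z)$, and $(E_{z,r},\Gamma_{z,r})$ is at distance less than $\eps$ from $(F,\Lambda)$. A \emph{cone} will mean a limit that is a cone with vertex $0$.

We transport $\theta$ to $E_j$. By (M3), each oriented face of $F$ determines a value on $E_j$ for large $j$, and these values add up to zero at triple points of $F$. Their dependence on $j$ is omitted from the notation. For an edge limit we write $L=\R e$ with $|e|=1$, and $x=w+ye$ with $w\perp e$, and $\rho=|w|$. The tangential and normal parts of a vector along $F$ are marked by $\top$ and $\perp$.

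The first lemma is a computation of Allard \cite{A75}.

\begin{lemma}\label{le:stat}
If $F$ is a limit and $\xi$ is a compactly supported $C^1$ field tangent to $\Lambda$, then $\int_F\dv_F\xi=0$.
\end{lemma}
\begin{proof}
A vertex can be cut off by \eqref{eq:area}, so we work near a line $L$. Let $\chi_\delta=\chi(\rho/\delta)$, where $\chi$ is nondecreasing, vanishes near $0$ and equals $1$ on $[1,\infty)$. Test stationarity with $\varphi\chi_\delta\nabla\rho$, where $\varphi\geq0$. The term containing $\chi'$ is nonnegative, so
$\dv_F\nabla\rho=(|e^\perp|^2+|(\nabla\rho)^\perp|^2)/\rho$
is locally integrable on $F$. Now $\xi$ is a bounded multiple of $e$ plus $O(\rho)$. Hence $|\nabla^F\chi_\delta\cdot\xi|\leq C(|e^\perp||(\nabla\rho)^\perp|/\rho+1)\mathbf 1_{\{\rho\leq\delta\}}$, whose integral tends to $0$ with $\delta$.
\end{proof}

Thus the monotonicity formula holds at all scales about any point of an interior limit, any point of $L$ for an edge limit, and the origin for a vertex limit. Tangent cones and blow-downs are indeed cones. If the density at such a center equals the density at infinity, then $F$ is conical about that center.

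A \emph{book with $k$ pages} is a union of $k$ distinct half-planes $\R_+v_i+L$, where the $v_i$ are unit vectors orthogonal to $e$. We orient the pages by $v_i\wedge e$.

\begin{lemma}\label{le:cyl}
Let $E_j\to F=\cN\times L$ be an edge limit, where $\cN\subseteq L^\perp$. Then $\cN$ is a finite tree with $k\in\{1,2,3\}$ unbounded edges, whose directions $v_i$ make angles of at least $120^\circ$. For large $j$, the values $a_1,\dots,a_k$ on these edges add up to the multiplicity $m$ of $T$ along $\Gamma_j$, and no nonempty subfamily has sum zero. Moreover, one of the following holds.
\begin{enumerate}
\item[(1)] $F$ is a book.
\item[(2)] $k=2$, and $\cN$ consists of $[0,p]$ and the two rays $p+\R_+v_i$, where $p=t(v_1+v_2)$, $t>0$, and the $v_i$ make an angle of $120^\circ$.
\item[(3)] $k=3$, and $\cN$ consists of the three rays $p+\R_+v_i$, where $p=-tv_l$ for some $l$ and $t>0$.
\end{enumerate}
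\end{lemma}
\begin{proof}
By (M1), $\cN\setminus\{0\}$ is a locally finite union of segments with triple junctions. Let $\sigma_1,\dots,\sigma_q$ be disjoint compact oriented segments in its regular part, with values $b_i$. Let $\cN'\subseteq L^\perp$ be a finite polygonal graph containing their endpoints. We claim that
\begin{equation}\label{eq:slice}
\text{if }\HM^1(\cN')<\sum\HM^1(\sigma_i),\text{ then }\sum b_i\partial\sigma_i\text{ does not bound in }\cN'\text{ for large }j.
\end{equation}
Let $\Delta$ be the cone from $0$ over $\cN'\cup\bigcup\sigma_i$. Put $Q_i=\sigma_i\times[-R,R]$ and $K=(\cN'\times[-R,R])\cup(\Delta\times\{\pm R\})$. For large $R$ we have $\HM^2(K)<\sum\HM^2(Q_i)$. If $\sum b_i\partial\sigma_i$ bounds in $\cN'$, then $\sum b_i\partial Q_i$ bounds in $K$. By (M3), diffeomorphisms tending to the identity in $C^1$ carry the $Q_i$ into the regular part of $E_j$. So Lemma \ref{le:surgery} proves \eqref{eq:slice}.

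Suppose first that $F$ is a cone, hence a book. By \eqref{eq:flux}, $\sum a_i=m\neq0$, and so $k\geq1$. We apply \eqref{eq:slice} to one or two of the segments $[\delta v_i,v_i]$, with $\delta$ small. If $v_1$ and $v_2$ make an angle less than $120^\circ$, take for $\cN'$ the Steiner tree of $\{0,v_1,v_2\}$ together with $[0,\delta v_1]\cup[0,\delta v_2]$. This contradicts \eqref{eq:slice}. Hence $0\leq|\sum v_i|^2\leq k-k(k-1)/2$, which gives $k\leq3$, and $\sum v_i=0$ if $k=3$. If $a_1=0$, take $\cN'=\{\delta v_1,v_1\}$. If $k=3$ and $a_1+a_2=0$, take $\cN'=[v_1,v_2]\cup[\delta v_1,\delta v_2]$, of length $\sqrt3(1+\delta)$. Both choices contradict \eqref{eq:slice}.

In general, the tangent cones of $F$ at $0$ and its blow-downs are books. By (M3), $\cN$ is a finite graph with $k\leq3$ unbounded edges and $k_0\geq1$ edges at $0$. Blowing down $E_j$ slowly gives the assertions on the $v_i$ and the $a_i$.

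If $\cN$ had a loop, we could take for the $\sigma_i$ its edges, slightly shortened, and for $\cN'$ the loop with the interior of $\sigma_1$ removed. This contradicts \eqref{eq:slice}. A component missing $0$ would give a nonempty subfamily of the $a_i$ with sum zero. So $\cN$ is a tree, and it has $k-k_0$ triple points away from $0$. By the balance at these points, the unit directions of the edges at $0$ add up to $\sum v_i$. When $k=3$ this excludes $k_0=1$, and makes the two edges opposite if $k_0=2$. Only the listed cases remain.
\end{proof}

For part (1) of the next lemma, compare \cite{D22,DG}.

\begin{lemma}\label{le:cones}
\begin{enumerate}
\item[(1)] The link of a cone $X$ is a finite geodesic net. In particular, $X$ coincides with a book near each point of $\Lambda\setminus\{0\}$.
\item[(2)] The densities of all cones form a Lebesgue null set.
\item[(3)] If edge cones $X_i$ converge to a book with $k$ pages, then $X_i$ is a book with $k$ pages for large $i$.
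\end{enumerate}
\end{lemma}
\begin{proof}
(1) Away from $\Lambda$, the link is a locally finite geodesic net with triple junctions, by (M1). At a point of $\Lambda\setminus\{0\}$ all tangent cones of $X$ are books. By (M3), the link consists near such a point of at most three regular arcs, which are geodesic.

(2) Rotate so that $\Lambda$ is one of finitely many fixed sets. Subdivide the link into arcs shorter than $\pi$. For a given graph, the total length is a smooth function of the positions of the vertices outside $\Lambda$, and the link is a critical point. There are countably many graphs, so Sard's theorem applies.

(3) We may assume that all the boundary lines equal $L$. For large $i$, the link of $X_i$ crosses $e^\perp$ exactly $k$ times, along great circles $c_1,\dots,c_k$. Let $s_i$ be the largest of the numbers $\dist(e,c_l)$ and of the distances from the triple points of the link to $\{\pm e\}$. Then $s_i\to0$. If $s_i=0$, the link consists of $k$ meridians.

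Suppose that $s_i>0$ along a subsequence. Then $(X_i\mp e)/s_i$ subconverge to cylinders $\cN_\pm\times L$. The planes of the $c_l$ are invariant under $x\mapsto-x$. So the unbounded edges of $\cN_\pm$ have directions $v_l$ and lie on lines $\pm o_l+\R v_l$. If one of the two trees had a triple point $p\neq0$, its lines would meet exactly at $p$, and the other tree would have the triple point $-p$. Lemma \ref{le:cyl} does not allow both $p$ and $-p$. Hence both cylinders are books. By (M3), this contradicts the choice of $s_i$.
\end{proof}

Since $\Gamma$ is only $C^1$, we need a substitute for the monotonicity formula for $E$ itself.

\begin{lemma}\label{le:mono}
For each $\eta>0$ there is $\delta>0$ such that $\Theta(z,s)\leq\Theta(z,r)+\eta$ whenever $z\in E$ and $0<s\leq r\leq\delta\ell(z)$. Consequently, every limit with a fixed center is a cone.
\end{lemma}
\begin{proof}
Otherwise there are $s_j\leq r_j$ with $r_j/\ell(z_j)\to0$, $\Theta(z_j,s_j)\to a$ and $\Theta(z_j,r_j)\to b<a$. Choose $c\in(b,a)$ that is not the density of a cone. Let $t_j\in[s_j,r_j]$ be the largest radius with $\Theta(z_j,t_j)=c$, and let $F$ be a limit of $E_{z_j,t_j}$. Its density ratio is at least $c$ at all radii $t\geq1$. Hence $r_j/t_j\to\infty$, and then the ratio equals $c$ for all $t\geq1$. A blow-down of $F$ is a cone of density $c$, a contradiction. It follows that $\lim_{r\to0}\Theta(z,r)$ exists, which gives the last assertion.
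\end{proof}

\section{Absence of thin tubes}

Let $\beta_k(F)$ be the distance from a pair $(F,\Lambda)$ to the compact set of books with $k$ pages and angles at least $120^\circ$. By compactness, (M3) and Lemma \ref{le:cones}(3), we can fix $\eps_0>0$ with two properties.
\begin{enumerate}
\item[(B1)] An edge cone with $\beta_k\leq\eps_0$ is a book with $k$ pages.
\item[(B2)] Let $F$ be an edge limit, or let $F=E_{z,r}$ with $z$ an edge point, $r\leq\eps_0\ell(z)$ and $L$ the tangent line at $z$. If $\beta_k(F)\leq\eps_0$, then in $\{1/10\leq\rho\leq10,\ |y|\leq10\}$ the set $F$ consists of $k$ regular graphs of $C^1$ norm at most $10^{-3}$ over the pages of a book.
\end{enumerate}

\begin{proposition}\label{prop:liouville}
Let $E_j\to F$ be an edge limit. If $\beta_k((F-q)/r)\leq\eps_0$ for all $q\in L$ and $r\geq2$, then $F$ is invariant under translations along $L$.
\end{proposition}
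\begin{proof}
By (B2), the map $(\rho,y)$ is a $k$-fold covering of a half-plane by $F\cap\{\rho\geq2\}$, with dilatation less than $3/2$. So this set consists of $k$ sheets. Each sheet has a conformal parametrization $f$ by the closed upper half-plane, for which $(\rho,y)\circ f$ is a $3/2$-quasiconformal homeomorphism of half-planes fixing $\infty$. Such a map is $O(|\zeta|^{3/2})$ at infinity.

Thus $w\circ f$ is harmonic, bounded on the real axis, and $o(|\zeta|^2)$. Subtracting the Poisson integral of its boundary values and reflecting, we get $w\circ f(\zeta)=c(\operatorname{Im}\zeta)v_i+O(1)$, with $c>0$ and $|v_i|=1$. So the $i$-th sheet lies within bounded distance of the half-plane $\R_+v_i+L$. By interior estimates for minimal graphs, its tangent planes are within $C/\rho$ of that half-plane. With $\tau=|e^\perp|$ we obtain
\begin{equation}\label{eq:decay}
|w^\perp|\leq C,\qquad \tau+|(\nabla\rho)^\perp|\leq C/\rho\qquad\text{on }F.
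\end{equation}
The blow-down of $F$ is the book with directions $v_i$. Blowing down $E_j$ slowly, we see from Lemma \ref{le:cyl} that the $v_i$ make angles of at least $120^\circ$, and that no nonempty subfamily of the values $a_i$ on the sheets has sum zero.

Let $R$ and $t$ be large, and put $F_t=F\cap\{\rho\leq t\}$. Let $\varphi=\varphi(y)\in[0,1]$ equal $1$ on $[-R,R]$, vanish outside $[-2R,2R]$, and satisfy $|\varphi'|\leq2/R$. We have $\dv_Fw=1+\tau^2$ and $w\cdot e^\top=-w^\perp\cdot e^\perp$. By \eqref{eq:decay}, $F\cap\{\rho=t\}$ consists of $k$ curves with length element at most $(1+C/t^2)\,dy$. Lemma \ref{le:stat}, applied to $\varphi^2w$ and cut off at $\rho=t$, gives
\begin{equation}\label{eq:upper}
\int_{F_t}\varphi^2(1+\tau^2)\leq(kt+C/t)\int\varphi^2dy+C\int_{F_t}\varphi|\varphi'|\tau.
\end{equation}

For a lower bound, consider a disk $D=\{\rho\leq t,\ y=y_0\}$ with $|y_0|\leq2R$. For large $j$, uniformly in $y_0$, the curve $\Gamma_j$ meets $D$ in one point $p_0$, and $E_j$ meets $\partial D$ transversally in $k$ regular points $p_1,\dots,p_k$. These $k+1$ points lie in one component of $E_j\cap D$. Otherwise $E_j\cap D$ splits into disjoint compact sets $A$ and $A'$, with $p_0\in A'$ and some $p_i\in A$. Take a piecewise smooth neighborhood of $A$ in $D$ whose closure misses $A'$. Its boundary cycle does not link $\Gamma_j$, and meets $E_j$ exactly at the points $p_i\in A$. Then \eqref{eq:flux} gives $\sum_{p_i\in A}a_i=0$, which is impossible.

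Join each $p_i$ to $2tv_i+y_0e$ by a segment, of length at most $t+C/t$, and join $p_0$ to $y_0e$. We obtain a continuum that contains a translate of $\{0,2tv_1,\dots,2tv_k\}$. By the angle condition and the solution of Steiner's problem for three points, its length is at least $2kt$. Hence $\HM^1(E_j\cap D)\geq kt-C/t-o(1)$. The coarea formula and the convergence of measures give
\[
\int_{F_t}\varphi^2\geq(kt-C/t)\int\varphi^2dy.
\]
Subtract this from \eqref{eq:upper}. Since $\HM^2(F_t\cap\{|y|\leq2R\})\leq CRt$, the Cauchy--Schwarz inequality yields
\[
\int_{F_t}\varphi^2\tau^2\leq C\frac Rt+C\Big(\frac tR\int_{F_t\cap\{|y|\geq R\}}\varphi^2\tau^2\Big)^{1/2}.
\]
Taking $t=R\to\infty$ shows that $\int_F\tau^2<\infty$. Taking next $t=KR$ and $R\to\infty$ gives $\int_F\tau^2\leq C/K$ for every $K\geq1$. So $e$ is tangent to $F$ almost everywhere. Lemma \ref{le:stat}, applied to fields $\psi e$, now gives $\int_F\partial_y\psi=0$ for all test functions $\psi$, which is the required invariance.
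\end{proof}

For a symmetric set $V\subseteq G$, let $E(V)$ be the union of the closures in $E^\circ$ of the faces whose values are not in $V$. We write $E_j(V)$ for its rescaled copy.

In the rest of this section $E_j$ converges to a book with $k$ pages and values $a_1,\dots,a_k$. We put
\begin{equation}\label{eq:V}
V_j=\Big\{\pm\sum_{i\in I}a_i:\ \emptyset\neq I\subseteq\{1,\dots,k\}\Big\}.
\end{equation}
For $z\in\Gamma_j\cap\B(0,3)$ let
\begin{equation}\label{eq:stop}
s_j(z)=\sup\{0<r\leq2:\beta_k((E_j-z)/r)\geq\eps_0\},
\end{equation}
with $\sup\emptyset=0$. Then $\bar s_j=\sup_zs_j(z)\to0$. The graphs given by (B2) at successive scales continue one another. Hence the following holds for large $j$.
\begin{enumerate}
\item[($*$)] At each positive scale $r\in[s_j(z),2]$, the $k$ graphs carry the values $a_1,\dots,a_k$. They contain every $x\in E_j$ such that $|x-z|=r$ and $x-z$ makes an angle of at least $\pi/4$ with $L$.
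\end{enumerate}

\begin{lemma}\label{le:disk}
Along a subsequence, there are $y_j\to0$ such that the disk $\{y=y_j,\ \rho\leq1\}$ misses $E_j(V_j)$.
\end{lemma}
\begin{proof}
We use induction on $k$. If $s_j(0)=0$ infinitely often, take $y_j=0$ and use ($*$). Otherwise put $K_j=\bar s_j^{-1/2}$ and start at $z=0$. As long as some $z'\in\Gamma_j$ satisfies $|z'-z|\leq K_js_j(z)$ and $s_j(z')>2s_j(z)$, move to $z'$. The process stops at a point $z_j$ with $|z_j|\leq2K_j\bar s_j\to0$.

The sets $E_j'=(E_j-z_j)/s_j(z_j)$ subconverge to a limit $F$ that satisfies the hypothesis of Proposition \ref{prop:liouville}, and $\beta_k(F)=\eps_0$. So $F$ is a cylinder with $k$ unbounded sheets that is not a book. For $k=1$ this contradicts Lemma \ref{le:cyl}, which starts the induction. For $k\geq2$ we are in case (2) or (3) of that lemma. All faces of $F$ then have values in $V_j$. Near $L$, the set $F$ coincides with a book with $k-1$ pages, whose values are sums of disjoint subfamilies of the $a_i$.

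Let $t_j\to0$ so slowly that $E_j'/t_j$ converges to this book, with these values, and that $E_j'(V_j)$ misses $\{t_j/2\leq\rho\leq2,\ |y|\leq1\}$. By induction, $E_j'(V_j)$ misses a disk of radius $t_j$ at height $o(t_j)$. It therefore misses the concentric disk of radius $2$. The rest of the required disk is covered by ($*$), applied at $z_j$.
\end{proof}

\begin{lemma}\label{le:tube}
If connected sets $A_j\subseteq E_j(V_j)$ meet a fixed bounded set, then $\diam A_j\to0$.
\end{lemma}
\begin{proof}
It suffices to prove this along a subsequence of any subsequence. By (M3) we may assume that points of $A_j$ converge to some $q\in L$. Given a small $\delta>0$, apply Lemma \ref{le:disk} after recentering near $q+\delta e$ and near $q-\delta e$. The two disks and the part of $\{\rho=\delta\}$ between them enclose $q$ and miss $E_j(V_j)$. So $\diam A_j\leq4\delta$ along a subsequence.
\end{proof}

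\section{Complexity of the multiplicities}

We define the \emph{complexity} $\kappa(A)\in\{0,1,\dots,\infty\}$ of a set $A\subseteq E$ recursively. We have $\kappa(A)=0$ if $A\cap E^\circ=\emptyset$. For $N\geq1$, we have $\kappa(A)\leq N$ if there is a symmetric $V\subseteq G$ with $\#V\leq N$ such that every connected subset of $A\cap E(V)$ has complexity at most $N-1$. This condition is preserved when $N$ increases or $A$ decreases. A point has complexity at most $6$. We use the same notation for rescaled sets.

The next lemma explains the definition. The \emph{type} of a finite tuple in $G$ is the set of all relations, with at most three terms and coefficients $\pm1$, that its entries satisfy. A term may be repeated. Tuples of a given length have finitely many types.

\begin{lemma}\label{le:algebra}
There is a function $\Phi(N,N')$ with the following property. Let $\mathcal F$ be a family of faces, and let $A$ be the union of their closures in $E^\circ$. Suppose that $\kappa(A)\leq N$, and that the values of the other faces touching $A$ lie in a set $W$ with $\#W\leq N'$. Then some weight agrees with $\theta$ outside $\mathcal F$ and takes at most $\Phi(N,N')$ values on $\mathcal F$.
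\end{lemma}
\begin{proof}
For $N=0$ the family is empty. Let $N\geq1$, and let $V$ be as in the definition of $\kappa(A)\leq N$. Leave unchanged the faces with values in $V$. Group the remaining faces of $\mathcal F$ according to the components of the union of their closures in $E^\circ$. Each component has complexity at most $N-1$, and its neighboring faces have values in $W\cup V$. Distinct components share no triple point, so they can be modified independently.

By induction, each component can be given at most $\Phi(N-1,N+N')$ values. List them as a tuple $g$ of that length, and list $W\cup V$ as a fixed tuple $w$. For each type of $(w,g)$ that occurs, choose one representative $g$, and substitute it in all components of that type. The relations defining a weight are preserved, and the number of values is now bounded in terms of $N$ and $N'$.
\end{proof}

An interior or edge cone $X$ is \emph{tame} if there are $\eps>0$ and $N$ such that $\kappa(E\cap\B(z,2r))\leq N$ whenever $(z,r)$ is $\eps$-close to $X$. This is an open condition on $X$. It fails exactly when $\kappa(E_j\cap\B(0,2))\to\infty$ for some blow-up sequence $E_j\to X$.

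Let $M\subseteq\Z$ consist of $0$ and the multiplicities of $T$, with both signs. Given a cone $X$ and $V\subseteq G$, put $V^+=V\cup M$ if all the books of $X$ along $\Lambda\setminus\{0\}$ have at most two pages. Put $V^+=(V\cup\{0\})+M$ otherwise.

\begin{lemma}\label{le:annulus}
For every cone $X$ there are $\eps>0$ and $N$ with the following property. If $(z,r)$ is $\eps$-close to $X$, there is a symmetric set $V=V(z,r)$ with $\#V\leq N$ such that:
\begin{enumerate}
\item[(a)] each element of $V$ is a value of a face that meets both $\partial\B(z,r/8)$ and $\partial\B(z,8r)$;
\item[(b)] each connected $A\subseteq E(V^+)$ that meets $\{r/4\leq|x-z|\leq4r\}$ has $\diam A\leq r/100$;
\item[(c)] if the books of $X$ along $\Lambda\setminus\{0\}$ are tame, each such $A$ has $\kappa(A)\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to check this for large $j$ along any blow-up sequence $E_j\to X$, with $N$ depending only on $X$. Let $V$ consist of the values on the finitely many faces of $X$. Then (a) follows from (M3). Also by (M3), $E_j(V)$ eventually misses each compact set disjoint from $\Lambda\cup\{0\}$.

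Let $A_j$ be as in (b), and choose $x_j\in A_j$ in the annulus. We may assume $x_j\to q\in\Lambda\setminus\{0\}$. Near $q$, the cone is a book with at most three pages, whose values lie in $V$ and have sum $m$. Each nonempty partial sum is some $a_i$, or $m$, or, for three pages, some $m-a_i$. So it lies in $V^+$. Blow up slowly about the point of $\Gamma_j$ nearest to $x_j$. Lemma \ref{le:tube} shows that $\diam A_j\to0$, which proves (b). If the book is tame, then $E_j$ has complexity bounded by the constant of that book in a fixed small ball about $q$. This proves (c).
\end{proof}

A face as in (a) at scale $r/2$ is too long to satisfy (b) at scale $r$. So whenever (a) and (b) hold at both scales,
\begin{equation}\label{eq:step}
V(z,r/2)\subseteq V(z,r)^+.
\end{equation}

Given an interior or edge blow-up sequence $E_j\to F$, call $q\in F$ \emph{good} if it has a neighborhood $U_q$ with $\limsup\kappa(E_j\cap U_q)<\infty$. If $F$ has a tame tangent cone at $q$, then $q$ is good.

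\begin{lemma}\label{le:union}
If $K$ is compact and all points of $F\cap K$ are good, then $\limsup\kappa(E_j\cap K)<\infty$.
\end{lemma}
\begin{proof}
For $q\in F\cap K$ choose $q_j\in E_j$ tending to $q$, with $q_j\in\Gamma_j$ if $q\in\Lambda$. Choose $r$ such that $\B(q,2r)\subseteq U_q$ and such that Lemma \ref{le:annulus}, for a tangent cone at $q$, applies to $(q_j,r)$ for large $j$. A connected subset of $E_j(V^+)$ that meets $\B(q,r/2)$ then lies in $U_q$. Finitely many of the balls $\B(q,r/2)$ cover $E_j\cap K$ for large $j$. Use the union of the corresponding sets $V^+$ in the definition of $\kappa$.
\end{proof}

\begin{proposition}\label{prop:tame}
All interior cones are tame, and so are all edge cones that are books.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $X$ be an interior or edge cone of density $\Theta_0$ that is not invariant along any line (in the edge case, not along $L$). Assume that all cones of the same kind and smaller density are tame. In the edge case assume also that $\Theta_0<3/2$, and that all interior cones and all books of density at most $\Theta_0$ are tame. We show that $X$ is tame.

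Suppose that $E_j\to X$ and $\kappa(E_j\cap\B(0,2))\to\infty$. Call \emph{centers} all points of the set under consideration in the interior case, and the points of its boundary curve in the edge case. For small $\eta>0$, the density of $X$ at each center $q\neq0$ is at most $\Theta_0-2\eta$. So all points other than $0$ are good. By Lemma \ref{le:union}, it suffices to show that $0$ is good along a subsequence.

If $\eta$ is small and $N$ is large, then (a)--(c) of Lemma \ref{le:annulus} hold with $V^+=V\cup M$ whenever $z$ is of the same kind as $X$, $r\leq\eta\ell(z)$, and
\[
|\Theta(z,t)-\Theta_0|\leq\eta\qquad\text{for }\eta r\leq t\leq r/\eta.
\]
Indeed, counterexamples with $\eta\to0$ and $N\to\infty$ would subconverge to a cone of density $\Theta_0$. Its books, if any, have density at most $\Theta_0<3/2$. So they are tame and have at most two pages, and Lemma \ref{le:annulus} applies.

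Write $\Theta_j$ for the density ratios of $E_j$. For centers $z\in\B(0,1)$ put
\[
t_j(z)=\sup\{0<t\leq1:\Theta_j(z,t)<\Theta_0-\eta\}.
\]
This function is lower semicontinuous. Let it attain its minimum $t_j$ at $z_j$. Then $t_j\leq t_j(0)\to0$. Any limit point of $z_j$ has density at least $\Theta_0-\eta$ in $X$, so $z_j\to0$. By Lemma \ref{le:mono}, $|\Theta_j(z_j,t)-\Theta_0|\leq\eta$ for $t_j<t\leq1$ and large $j$.

Thus (a)--(c) hold about $z_j$ at all scales $r=2^{-i}\eta>t_j/\eta$, $i\geq0$. By \eqref{eq:step}, all the corresponding sets $V^+$ lie in $W_j=V(z_j,\eta)\cup M$, which has bounded cardinality. A connected subset of $E_j(W_j)\cap\B(z_j,\eta)$ either meets one of the annuli, and then has complexity at most $N$, or lies in $\B(z_j,t_j/\eta)$.

It remains to bound the complexity in this last ball, and we may assume $t_j>0$. Let $F$ be a limit of $(E_j-z_j)/t_j$. For each center $z\in\B(0,1)$ there is $t\in[t_j/2,1]$ with $\Theta_j(z,t)<\Theta_0-\eta$. By Lemma \ref{le:mono}, the density of $F$ at each center is at most $\Theta_0-\eta$. So all tangent cones of $F$ are tame, and Lemma \ref{le:union} gives the bound.

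\emph{Step 2.} Let $X$ be a book with $k$ pages. Assume that all interior cones and all edge cones of density less than $k/2$ are tame. We show that $X$ is tame.

Otherwise there are $E_j\to X$ and connected sets $A_j\subseteq E_j(V_j)\cap\B(0,2)$ with $\kappa(A_j)\to\infty$, where $V_j$ is given by \eqref{eq:V}. Take $x_j\in A_j$, a nearest point $z_j\in\Gamma_j$, and $s_j=s_j(z_j)$ as in \eqref{eq:stop}. By ($*$), we have $s_j>|x_j-z_j|>0$. Let $F$ be a limit of $(E_j-z_j)/s_j$. Then $\beta_k(F)=\eps_0$, and by (B1) the blow-downs of $F$ are books with $k$ pages.

The ratio $\diam A_j/s_j$ is bounded. If not, we could blow down slowly, at scales between $s_j$ and $\diam A_j$. By ($*$) the page values would still be the $a_i$, contradicting Lemma \ref{le:tube}.

The density of $F$ at every $q\in L$ is less than $k/2$. Otherwise $F$ would be conical about $q$, hence a book with $k$ pages, contrary to $\beta_k(F)=\eps_0$. So all tangent cones of $F$ are tame. Lemma \ref{le:union} now bounds $\kappa(A_j)$, a contradiction.

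\emph{Step 3.} If some cone of a given kind is not tame, compactness provides one of least density. Interior cones that are invariant along a line are planes or unions of three half-planes at $120^\circ$, and they are tame by (M3). So Step 1 shows that all interior cones are tame. Let $\Theta_0\leq\infty$ be the least density of an edge cone that is not tame. By Step 2, all books of density at most $\Theta_0$ are tame. Step 1 then excludes $\Theta_0<3/2$. Since books have density at most $3/2$, all of them are tame.
\end{proof}

\section{A Lipschitz boundary}

We use a shrinking mapping telescope of the double cover of the circle. A fine pattern of small loops will force a size minimizer to follow the telescope, and the multiplicity will then double at each stage. The notation of Sections 2--5 is not used here.

Let $n\geq4$, let $t$ be the last coordinate of $\R^n$, and put $\lambda=3/4$. Let $\gamma$ be the boundary of a square in $\{t=1\}$. There is a polyhedral M\"obius band $P_0\subseteq\{\lambda\leq t\leq1\}$ such that:
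\begin{itemize}
\item its boundary is $P_0\cap\{t=1\}=\gamma$, and its core is $P_0\cap\{t=\lambda\}=\lambda\gamma$;
\item it coincides with the cone over $\gamma$ in $\{0.9\leq t\leq1\}$;
\item $t$ is nonconstant on each of its triangles.
\end{itemize}
To construct it, take a thin band with one half twist along a square in $\R^3$. Lift it to $\R^4$ by a piecewise linear function increasing from $\lambda$ on the core to $0.8$ on the boundary. The boundary is unknotted, so the trace of a piecewise linear isotopy joins it to $0.9\gamma$.

Put $\widehat P=\{0\}\cup\bigcup_{j\in\Z}\lambda^jP_0$ and $P=\widehat P\cap\{t\leq1\}$. Let $\gamma_j=\lambda^j\gamma$, and let $M_j$ be the annulus obtained by cutting $\lambda^jP_0$ along its core. We orient them so that
\begin{equation}\label{eq:double}
\partial M_j=\gamma_j-2\gamma_{j+1}.
\end{equation}
Fix a small $\eps>0$, and put $P_\eps=\{x:\dist(x,P)\leq\eps t(x)\}$. Constants $C$ below depend only on $P$.

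Choose finitely many disjoint closed squares $Q$ of diameter at most $\eps$ in the interiors of the triangles of $P_0$, covering all of $P_0$ except an area $\eps$. Choose $0<\delta\leq\eps/2$ so that the normal boxes $Q\times\B^{n-2}(0,\delta)$ are disjoint and lie in $\{\lambda<t<1\}$. Divide each $Q$ into equal square cells of side $h\leq\delta\eps^2$. In each cell draw $K\geq1/\eps$ concentric square loops that cut it into $K+1$ regions of equal area. Let $u_0(x)$ be the number of loops surrounding $x$. Let $\Sigma$ be the sum of the current $\sum_Qu_0[Q]$ and of its images under $x\mapsto\lambda^jx$, $j\geq1$. It is an integral current supported in $P$.

List the loops in $P_0$ as $c_1,\dots,c_p$. Attach thin polyhedral bands from $\gamma$ to $c_1$, from each $c_i$ to $c_{i+1}$, and from $c_p$ to $\lambda c_1$. Add the images of all but the first band under $x\mapsto\lambda^jx$, $j\geq1$. By general position, the bands can be taken in $P_\eps\cap\{t\leq1\}$, mutually disjoint, and meeting the loops only in their ends. After a half twist if necessary, the boundary of each band cancels both segments to which it is attached. Let $R$ be the sum of the bands, taken so thin that $\mass(R\mr\{t\leq r\})\leq\eps r^2$ for all $r>0$. Then
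\[
\gamma+\partial\Sigma+\partial R=[\Gamma]
\]
for a Jordan curve $\Gamma\subseteq P_\eps$ of finite length. Away from $0$ it is locally a finite polygon. Near $0$ it consists of two strands, each mapped into itself by $x\mapsto\lambda x$. By scaling and compactness, the shorter arc between two of its points has length at most a fixed multiple of their distance. So $\Gamma$ is a bi-Lipschitz circle.

Let $S\in\RC_2(\R^n)$ satisfy $\partial S=[\Gamma]$, and put $S'=S-R$. Let $\mu(A)=\size(S\mr A)$ and $\mu'(A)=\size(S'\mr A)$. These measures agree outside $P_\eps$, and differ by at most $\eps r^2$ on subsets of $\{t\leq r\}$.

\begin{lemma}\label{le:lower}
For $0\leq a<b\leq1$,
\[
\mu(P_\eps\cap\{a<t<b\})\geq\HM^2(P\cap\{a<t<b\})-C\eps b^2.
\]
\end{lemma}
\begin{proof}
We claim that the box over $Q$ has $\mu'$-measure at least $(1-3\eps)\HM^2(Q)$. We may assume that this measure is at most $\HM^2(Q)$. Then for some $\delta'<\delta$, the slice of $S'$ by $\operatorname{int}Q\times\partial\B^{n-2}(0,\delta')$ has finite mass and size at most $\HM^2(Q)/\delta$. Project $S'\mr(\operatorname{int}Q\times\B^{n-2}(0,\delta'))$ onto $Q$, and let $u$ be the multiplicity of the image. In $\operatorname{int}Q$, the boundary of $(u-u_0)[Q]$ is the projected slice. So $u-u_0$ is an integer valued $BV$ function whose jump set has length at most $\HM^2(Q)/\delta$.

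The cells in which this length exceeds $\eps h$ have total area at most $\eps\HM^2(Q)$. In any other cell, $u-u_0$ is constant on all horizontal segments except a fraction $\eps$, and likewise on vertical segments. By Fubini's theorem it equals a single constant on a fraction $1-\eps$ of the cell. Each level set of $u_0$ occupies at most a fraction $\eps$. So $u$ vanishes on at most a fraction $2\eps$ of the cell. Projection does not increase size, and the claim follows.

The same estimate holds in the dilated boxes. Sum over those contained in $\{a<t<b\}$. Their squares cover $P\cap\{a<t<b\}$ up to an area $C\eps b^2$.
\end{proof}

\begin{lemma}\label{le:near}
Let $\eta>0$ be small enough, and let $\eps$ be small enough in terms of $\eta$. If $S$ minimizes size, then $\dist(x,P)\leq4\sqrt\eta\,t(x)$ for all $x\in\spt S'$.
\end{lemma}
\begin{proof}
Comparison with cones gives the monotonicity formula for $\mu$ away from $\Gamma$. Hence
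\begin{equation}\label{eq:dens}
\mu(\B(x,r))\geq\pi r^2\qquad\text{if }x\in\spt S\text{ and }\B(x,r)\cap\Gamma=\emptyset.
\end{equation}
Put $g(r)=\mu(\{t<r\})-\HM^2(P\cap\{t<r\})$. By \eqref{eq:double}, the current $\Sigma+R+\sum_{0\leq j<J}2^jM_j$, plus $2^J$ times the cone over $\gamma_J$, has boundary $[\Gamma]$. Letting $J\to\infty$ gives $\mu(\R^n)\leq\HM^2(P)+\eps$. By Lemma \ref{le:lower},
\begin{equation}\label{eq:global}
\mu(\R^n\setminus P_\eps)\leq C\eps,\qquad g(r)\leq C\eps\quad(0<r\leq1).
\end{equation}

We prove that $g(\lambda^j)\leq\eta\lambda^{2j}$ for all $j\geq0$. For $j=0,1$ this follows from \eqref{eq:global}. Suppose it holds for $j$, and put $r=\lambda^j$. Then $\mu(\{t<r\})\leq Cr^2$, and Lemma \ref{le:lower} gives $\mu(\{t<r\}\setminus P_\eps)\leq2\eta r^2$. Applying \eqref{eq:dens} with radius $\sqrt\eta\,r$, we get
\begin{equation}\label{eq:close}
\dist(x,P)\leq2\sqrt\eta\,r\qquad\text{for }x\in\spt S'\cap\{t\leq\lambda r\}.
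\end{equation}
Therefore $\int_{\{t\leq\lambda r\}}\dist(x,P)\,d\mu'\leq C(\eta^{3/2}+\eps)r^3$. By the coarea formula there is $s\in(0.92\lambda r,0.98\lambda r)$ such that the slices of $S'$ and $\Sigma$ at $\{t=s\}$ are integral, $\mu(\{t=s\})=0$, and the slice $\sigma$ of $S'$ is carried by a set $A$ with
\[
\int_A\dist(x,P)\,d\HM^1\leq C(\eta^{3/2}+\eps)r^2.
\]

Near this level, $P$ is the cone over $\gamma$. By \eqref{eq:close}, we may retract $\spt\sigma$ onto $s\gamma$ inside $\{t=s\}$ by a $C$-Lipschitz map $\psi$ with $|\psi(x)-x|\leq C\dist(x,P)$. This map fixes $\spt\partial\sigma\subseteq s\gamma$. The linear homotopy gives a current $H$ with
\[
\partial H=\sigma-\psi_\sharp\sigma,\qquad\size(H)\leq C(\eta^{3/2}+\eps)r^2.
\]
The boundary of $(S'-\Sigma)\mr\{t<s\}-H$ is a cycle in $s\gamma$, hence an integer multiple of $s\gamma$. By \eqref{eq:double}, it bounds a current $Y$ supported in the union of $P\cap\{t\leq s\}$ and the cone over $\gamma_J$, for any large $J$.

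In $S=S'+R$, replace $S'\mr\{t<s\}$ by $\Sigma\mr\{t<s\}+H+Y$. Minimality gives $g(s)\leq C(\eta^{3/2}+\eps)r^2$. By Lemma \ref{le:lower},
\[
g(\lambda^2r)\leq g(s)+C\eps r^2\leq C(\eta^{3/2}+\eps)r^2\leq\eta(\lambda^2r)^2.
\]
This completes the induction, so \eqref{eq:close} holds for every $r=\lambda^j$, $j\geq0$. It implies the lemma where $t(x)\leq\lambda$, and in particular $0$ is the only point of $\spt S'$ with $t\leq0$. Where $t(x)>\lambda$, use \eqref{eq:dens} and \eqref{eq:global}.
\end{proof}

\section{Minimum of Plateau's problem}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
Let $\alpha(T)$ and $\beta(T)$ be the left and right sides. The number $\beta(T)$ does not depend on the null set $B\supseteq\spt T$. Suppose that $T-T'=\partial R$ with $R\in\RC_d(\R^n)$ and $\HM^d(\spt T')=0$. Then
\begin{equation}\label{eq:stable}
|\alpha(T)-\alpha(T')|\leq\mass(R),\qquad|\beta(T)-\beta(T')|\leq\mass(R).
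\end{equation}
The first inequality follows from $\size(R)\leq\mass(R)$. For the second, we may take $R$ of least mass, by the compactness theorem applied to the cycles that can be added to it. Its density is then at least $1$ at every point of $\spt R\setminus\spt\partial R$, so $\HM^d(\spt R)\leq\mass(R)$. Adding $\spt R\cup\spt T\cup\spt T'$ to a competitor for one boundary gives a competitor for the other.

Let $\partial S=T$ and $\eps>0$. By Vitali's covering theorem there is a finite sum $S_1$ of disjoint closed $C^1$ disks with nonzero integer multiplicities such that $\mass(S-S_1)<\eps$. By \eqref{eq:stable},
\[
\beta(T)\leq\HM^d(\spt S_1)+\eps=\size(S_1)+\eps\leq\size(S)+2\eps.
\]
So $\beta(T)\leq\alpha(T)$. Next, the deformation theorem applied to $\partial S_1$ gives a polyhedral boundary $T'$ with $T-T'=\partial R$ and $\mass(R)<2\eps$. Its support is an $\HM^d$-null Lipschitz neighborhood retract. So $\alpha(T')=\beta(T')$ by \cite[Corollary 1.3]{FFL}, and \eqref{eq:stable} gives $\alpha(T)\leq\beta(T)+4\eps$.
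\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We return to the notation of Sections 2--5. By the inequality $\beta\leq\alpha$ just proved, it suffices to find $S\in\IC_2(\R^n)$ supported in $E$, with $\partial S=T$ and with the stated bound on its multiplicity.

From now on $V^+=(V\cup\{0\})+M$. Enlarging $V^+$ preserves the conclusions of Lemma \ref{le:annulus}. By Lemma \ref{le:mono}, Proposition \ref{prop:tame} and compactness, these conclusions hold about each $z\in E$ at all sufficiently small scales, with $N$ depending only on $z$, and including the bound in (c). Cover $E$ by finitely many balls $\B(z_l,r_l)$ such that they hold about $z_l$ for all $r\leq r_l$, with a common $N$. Put $Z=\{z_l\}$, and for $i\geq0$ put
\[
r_{l,i}=2^{-i}r_l,\qquad W_{l,i}=V(z_l,r_{l,i})^+,\qquad\mathcal A_{l,i}=\{r_{l,i}/4\leq|x-z_l|\leq4r_{l,i}\}.
\]
For each arc of $\Gamma$ choose a small linking $(n-2)$-sphere that meets $E$ transversally, at finitely many regular points. Let $W_*$ be the set of values at these points.

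Let $H\subseteq G$ be generated by $1$, $W_*$ and the sets $W_{l,0}$. It is free of finite rank, and we fix a norm on $H\otimes\R$. By \eqref{eq:step}, $W_{l,i+1}\subseteq W_{l,i}+M$. So the elements of $W_{l,i}$ lie in $H$ and have norm at most $C(1+i)$.

\emph{Basic faces.} Call a face \emph{basic} if it meets one of the linking spheres, or if it meets some $\mathcal A_{l,i}$ and has its value in $W_{l,i}$. For $x\notin Z$, let $i_l(x)$ be the least $i\geq0$ with $|x-z_l|\geq r_{l,i}/2$, and put $\omega(x)=1+\max_li_l(x)$. If $x$ lies in the closure of a basic face, then the value of that face belongs to
\begin{equation}\label{eq:W}
W_*\cup\bigcup_l\ \bigcup_{|i-i_l(x)|\leq5}W_{l,i}.
\end{equation}
Indeed, suppose that the face meets $\mathcal A_{l,i}$ and $|i-i_l(x)|>5$. Then it meets $\mathcal A_{l,i_l(x)}$ and has diameter greater than $r_{l,i_l(x)}/100$. By (b), its value lies in $W_{l,i_l(x)}$. The set \eqref{eq:W} has bounded cardinality, and its elements have norm at most $C\omega(x)$.

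\emph{The other faces.} Call a \emph{cluster} a component of the union of the closures in $E^\circ$ of the faces that are not basic. Clusters are path connected. Suppose that a cluster $A$ contains a point $x$ with $r_{l,i}/2\leq|x-z_l|\leq r_{l,i}$. The part of $A$ in the interior of $\mathcal A_{l,i}$ lies in $E(W_{l,i})$. By (b), no path in $A$ from $x$ leaves $\B(x,r_{l,i}/50)$. Thus $A\subseteq E(W_{l,i})$, $\diam A\leq r_{l,i}/100$ and $\kappa(A)\leq N$.

Every cluster contains such a point for some $(l,i)$. The diameter bound also shows that clusters miss $Z$, and that each function $i_l$ varies by at most $2$ on a cluster. By \eqref{eq:W}, the values of the basic faces touching $A$ can be listed as a tuple $w_A\in H^{N'}$, where $N'$ does not depend on $A$ and $|w_A|\leq C\omega(x)$ for all $x\in A$. By Lemma \ref{le:algebra}, we can modify $\theta$ on each cluster so that its values there form a tuple $g_A\in G^{\Phi}$, where $\Phi=\Phi(N,N')$.

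\emph{Passage to integers.} For each of the finitely many types $\mathfrak t$, let $H_{\mathfrak t}$ be the group of those $w\in H^{N'}$ for which some $(w,g)$, with $g\in G^\Phi$, satisfies all the relations in $\mathfrak t$. This group is free of finite rank. Choosing $g$ on a basis, we get a homomorphism $\sigma_{\mathfrak t}:H_{\mathfrak t}\to G^\Phi$ such that $(w,\sigma_{\mathfrak t}w)$ always satisfies these relations. On each cluster replace $g_A$ by $\sigma_{\mathfrak t}w_A$, where $\mathfrak t$ is the type of $(w_A,g_A)$. The result is a weight $\theta'$ that agrees with $\theta$ on the basic faces and takes values in a finitely generated group $H'\supseteq H$.

Lift a basis of $H'$ to integer sequences and evaluate at a large index. This gives a homomorphism $\chi:H'\to\Z$ with $\chi(1)=1$. The map $\chi|_H$ and the coordinates of the finitely many maps $\chi\circ\sigma_{\mathfrak t}$ extend to linear forms. Hence the integer weight $\chi\circ\theta'$ satisfies
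\[
|\chi\circ\theta'(x)|\leq C\omega(x)\leq C(1+|\log\dist(x,Z)|).
\]
By (M1) and \eqref{eq:area} it is integrable on $E$, so it is the multiplicity of some $S\in\RC_2(\R^n)$.

The weight relations give $\partial S=0$ near $E^\circ$. The support of a flat $1$-chain has no isolated point \cite[4.1.20]{Federer}, so $\spt\partial S\subseteq\Gamma$. By the constancy theorem \cite[4.1.31]{Federer}, $\partial S$ has constant multiplicity on each open arc. This multiplicity is the intersection number of $S$ with the linking sphere. That sphere meets only basic faces. So \eqref{eq:flux} and $\chi(1)=1$ show that it is the multiplicity of $T$. Thus $\partial S-T$ is supported in a finite set, and vanishes. In particular $S\in\IC_2(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We use the notation of Section 6. The set $\widehat P\setminus\{0\}$ projects to a compact subpolyhedron of the piecewise linear manifold $\{t>0\}/(x\sim\lambda x)$. Lift a piecewise linear deformation retraction of a regular neighborhood, and let $\Pi$ be its final map, with $\Pi(0)=0$. Then $\Pi(\lambda x)=\lambda\Pi(x)$. By scaling and compactness, $\Pi$ is a Lipschitz retraction of $\{\dist(x,\widehat P)\leq\delta_0t(x)\}$ onto $\widehat P$, for some $\delta_0>0$.

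Choose $\eta$ and $\eps$ as in Lemma \ref{le:near}, with $4\sqrt\eta<\delta_0$, and let $\Gamma$ be the corresponding curve. Suppose that $S$ minimizes size. Then $\Pi_\sharp S'-\Sigma$ is an integral current in $\widehat P$ with boundary $\gamma$. By the constancy theorem it equals $\sum_{j\in\Z}m_jM_j$ for some integers $m_j$. By \eqref{eq:double}, $m_j=2m_{j-1}$ for $j\neq0$, and $m_0=2m_{-1}+1$. The support is compact, so $m_j=0$ for $j<0$, and $m_j=2^j$ for $j\geq0$. The mass of this current is therefore
\[
\HM^2(P_0)\sum_{j\geq0}(2\lambda^2)^j=\HM^2(P_0)\sum_{j\geq0}(9/8)^j=\infty,
\]
a contradiction.
\end{proof}

\end{document}
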